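\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cok}{\operatorname{cok}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fo}{\mathfrak o}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{qu}[equation]{Question}
\newtheorem{standing}[equation]{Standing notation}

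\title[The factor problem is decidable]{The factor problem for irreducible shifts of finite type is decidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
There is an algorithm which decides whether one irreducible shift of finite type is a factor of another.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A system $(Y,T)$ is a \emph{factor} of a system $(X,S)$ if some continuous surjection $X\to Y$ intertwines $S$ and $T$. It is an \emph{eventual factor} if $(Y,T^n)$ is a factor of $(X,S^n)$ for all large $n$. A square matrix $A$ over $\Z_+$ defines a shift of finite type (SFT) $\sigma_A$. Our main result is the following.

\begin{thm}\label{main}
There is an algorithm which, given irreducible matrices $A,B$ over $\Z_+$, decides whether $\sigma_B$ is a factor of $\sigma_A$.
\end{thm}

When $\sigma_A$ has the larger entropy, Boyle's theorem of 1983 \cite{Boyle83} gives a finite test on periodic points. So the problem is the case of equal entropy, and it reduces at once to mixing SFTs. Here the main invariant is the dimension module $G_A=\cok(I-tA)$. Kitchens, Marcus and Trow \cite{KMT} showed that if $\sigma_B$ is an eventual factor of $\sigma_A$, then $G_B$ is a quotient of a closed submodule of $G_A$. This settled the eventual factor problem when the spectrum of $A$ is simple. Ashley \cite{Ashley}, sharpening work of Boyle, Marcus and Trow \cite{BMT}, determined when there is a right closing factor map. The general problem is the subject of the Equal Entropy Factors Conjecture \cite[Sec.~7]{OPSD}.

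An algebraic criterion does not by itself give an algorithm. When $A$ has repeated eigenvalues, the closed submodules of $G_A$ which map onto $G_B$ can fall into infinitely many isomorphism classes (Remark \ref{infinitely}). The question of whether one exists is a nonlinear Diophantine problem. The heart of the paper is its solution.

\begin{thm}\label{subquotient}
There is an algorithm which, given nonnilpotent square integer matrices $A,B$ and a polynomial $\chi$ over $\Z$, decides whether $G_B$ is a quotient of a closed submodule $H$ of $G_A$ such that $t^{-1}$ has characteristic polynomial $\chi$ on $H\otimes\Q$.
\end{thm}

The case in which $G_A$ and $G_B$ have the same rank is the decidability of shift equivalence over $\Z$, due to Kim and Roush \cite{KR88}, who also studied the case $H=G_A$ \cite{KRepi}. An isomorphism problem can be treated as an orbit problem for an arithmetic group, as in \cite{GS}. For subquotients we prove instead a local-to-global principle. We attach to a subquotient a list of determinants, of two kinds. Those of the first kind are units away from a known finite set of primes. Those of the second kind can be divisible by any prime, and give no obstruction. Once the first kind are prescribed, $p$-adic solutions at finitely many primes can be approximated by a global solution. Theorem \ref{subquotient} also shows that eventual factoring of mixing SFTs is decidable (Corollary \ref{corollary}).

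To deduce Theorem \ref{main}, we need to know which subquotients give rise to factor maps. The answer (Theorem \ref{criterion}) depends only on $\chi$. We know of no published proof of such a criterion, so we prove it in Sections \ref{secCriterion}--\ref{secRealize}. Boyle \cite{Boyle24} passed from eventual conjugacy to flow equivalence by block triangular equivalences of $I-tA$ over $\Z[t]$. We use such equivalences to pass from eventual factors to factors. Section \ref{secArithmetic} proves Theorem \ref{subquotient}, and can be read directly after Section \ref{secBackground}. Section \ref{secMain} completes the proof of Theorem \ref{main}.

\section{Background}\label{secBackground}

For general facts on SFTs see \cite{LM}, and for the algebra see \cite{BS}. Matrices act on row vectors. For an $n\times n$ matrix $D$ over $\Z[t]$, put $\cok D=\Z[t]^n/\Z[t]^nD$. The \emph{column cokernel} of $D$ is $\Z[t]^n/D\,\Z[t]^n$.

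The \emph{dimension module} of an $n\times n$ integer matrix $A$ is $G_A=\cok(I-tA)$. It is annihilated by $\det(I-tA)$, so $t$ acts invertibly, and $s=t^{-1}$ acts as a polynomial in $t$. One can identify $G_A\otimes\Q$ with $\Q^nA^n$ and $s$ with $A$. Then
\[
G_A=\bigcup_{k\ge0}s^{-k}\Lambda_A,\qquad\text{where }\Lambda_A=\Z^nA^n .
\]
Conjugate SFTs have isomorphic dimension modules. A submodule $H$ of $G_A$ is \emph{closed} if the group $G_A/H$ is torsion free; equivalently, $H=G_A\cap(H\otimes\Q)$. Any torsion free quotient of a submodule of $G_A$ is again the dimension module of an integer matrix. Indeed it is finitely generated over $\Z[t]$, and the $\Z[s]$-span of a finite generating set is an $s$-invariant lattice.

Define integers $o_n(A)$ by $\det(I-tA)=\prod_{n\ge1}(1-t^n)^{o_n(A)}$. Then $\tr A^n=\sum_{d|n}d\,o_d(A)$. For $A$ over $\Z_+$, $o_n(A)$ is the number of orbits of length $n$ of $\sigma_A:X_A\to X_A$. If $A$ is primitive with spectral radius $\lambda>1$, then $o_n(A)\sim\lambda^n/n$.

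We will use the following results.

\begin{thm}\label{known}
Let $A,B$ be primitive matrices, with spectral radii $\lambda_A,\lambda_B$.
\begin{enumerate}
\item \textup{\cite{Krieger}} If $\lambda_A<\lambda_B$ and $o_n(A)\le o_n(B)$ for all $n$, then $\sigma_A$ embeds in $\sigma_B$.
\item \textup{\cite{Boyle83}} If $\lambda_A>\lambda_B$, then $\sigma_B$ is a factor of $\sigma_A$ if and only if
\begin{equation}\label{periodic}
\tr A^n>0\implies\tr B^n>0\qquad(n\ge1).
\end{equation}
\item \textup{\cite{Ashley}} If $\lambda_A=\lambda_B$, then there is a right closing factor map from $\sigma_A$ onto $\sigma_B$ if and only if \eqref{periodic} holds and $G_B$ is a quotient of $G_A$.
\end{enumerate}
\end{thm}

We also use that the first order theory of the valued field $\Q_p$ is decidable, uniformly in $p$ \cite{AK,Ershov}, and that the ring of integers, class group and unit group of a number field are computable \cite{Lenstra}.

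The edges of our graphs may have positive integer lengths. Such a graph is described by a square matrix $B(t)$ over $t\Z_+[t]$. It \emph{presents} the edge SFT of the graph obtained by subdividing its edges, and this SFT has dimension module $\cok(I-B(t))$ \cite{BW,BS}.

Suppose the vertices are partitioned into sets $\cV$ and $\cU$. A \emph{return} is a nonempty path with both ends in $\cV$ and all interior vertices in $\cU$. The \emph{forward expansion} of order $L$ replaces the edges leaving $\cV$ by two kinds of new edges: the returns with at most $L$ edges, and the paths of $L$ edges which start in $\cV$ and then stay in $\cU$. A bi-infinite path is cut into edges of the new graph by a local rule, so the two SFTs are conjugate. The returns are unchanged. The new matrix $B^+$ satisfies
\begin{equation}\label{expansion}
I-B^+=\begin{pmatrix}I&J\\0&I\end{pmatrix}(I-B),\qquad J=\sum_{i=0}^{L-2}B_{\cV\cU}B_{\cU\cU}^{\,i}.
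\end{equation}
\emph{Backward expansion} is the same operation with time reversed.

\section{The factor criterion}\label{secCriterion}

\begin{thm}\label{criterion}
Let $A,B$ be primitive matrices with the same spectral radius $\lambda$. Then $\sigma_B$ is a factor of $\sigma_A$ if and only if $G_B$ is a quotient of a closed submodule $H$ of $G_A$ such that for all $n\geq 1$,
\begin{equation}\label{trace}
\tr B^n=0\implies\tr A^n=\tr(s^n\,|\,H\otimes\Q)=0 .
\end{equation}
\end{thm}

The existence of a subquotient is the necessary condition of \cite{KMT}. We derive it in a way that also gives \eqref{trace}.

\begin{proof}[Proof of necessity]
After recoding $A$, the factor map is given by a homomorphism of irreducible graphs. Let $\Omega_v$ be the set of vertices over the vertex $v$ of $B$. For an edge $e:v\to w$, let $M_e$ be the $\Omega_v\times\Omega_w$ matrix counting the edges over $e$. Since the entropies agree, there are no diamonds \cite[Theorem 8.1.16]{LM}. So the product $M_u$ along any path $u$ is a zero-one matrix.

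Let $\xi,\zeta$ be positive right eigenvectors of $A,B$. For $x\in\Q^{\Omega_v}$ put $\omega(x)=x\xi/\zeta_v$. Then
\[
\omega(x)=\sum_{e:v\to w}\frac{\zeta_w}{\lambda\zeta_v}\,\omega(xM_e),
\]
where the sum is over all edges leaving $v$. The weights are positive and sum to $1$. Among the finitely many rows of the matrices $M_u$, consider those on which $\omega$ is largest. This set is carried into itself by the $M_e$, so it meets every $\Z^{\Omega_v}$. Let $L_v$ be the set of integer points in the rational span of its elements in $\Z^{\Omega_v}$. Then $L_vM_e\subset L_w$, and $\omega(xM_e)=\omega(x)$ for $x\in L_v$.

The groups $\omega(L_v)$ are infinite cyclic and increase along edges, so they coincide. Rescaling $\omega$ gives surjections $L_v\to\Z$. Their sum is a surjection from $L=\bigoplus_vL_v$ which intertwines $A$ and $B$. The lattice $L$ is $A$-invariant and is a direct summand of $\bigoplus_v\Z^{\Omega_v}$. Passing to direct limits gives a closed submodule $H$ which maps onto $G_B$. Finally, $\tr A^n$ and $\tr(A^n|L)$ are sums over the closed paths of length $n$ in the graph of $B$. This gives \eqref{trace}.
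\end{proof}

For sufficiency, by Theorem \ref{known}(3) it is enough to construct a mixing SFT which has dimension module $G_A$ and factors onto $\sigma_B$. The case $\lambda=1$ is trivial.

\begin{standing}\label{standingnotation}
Through Section \ref{secRealize}, $\lambda>1$ and $H$ is as in Theorem \ref{criterion}. Choose integer matrices $A',A''$ with $G_{A'}\cong\ker(H\to G_B)$ and $G_{A''}\cong G_A/H$. Put
\[
k(t)=\det(I-tA'),\qquad q(t)=\det(I-tA'').
\]
Then $\det(I-tA)=k\,q\det(I-tB)$. By \eqref{trace}, $\tr B^n=0$ implies $\tr(A')^n=\tr(A'')^n=0$. By the Perron theorem we may fix $1<\mu<\theta<\lambda$ with $\mu$ larger than the spectral radii of $A'$ and $A''$.

Let $\cA_\R$ be the Banach algebra of real power series with finite norm $\|\sum a_nt^n\|=\sum|a_n|\theta^{-n}$. Let $\cA$ be the closed subring of series with integer coefficients. (Such rings were studied by Harbater \cite{Harbater}.) The norm of a matrix is the sum of the norms of its entries. Note that $\Z[t]$ is dense in $\cA$, that $k$ and $q$ are units of $\cA$, and that an element of $\cA$ of norm less than $\theta^{-n}$ is divisible by $t^n$.
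\end{standing}

\section{Frames}

A frame is a model for the fiber of a factor map over one vertex. The notion is close to that of a box in the theory of unambiguous monoids of relations \cite{BPR}.

\begin{de}
A \emph{frame} is a finite set $\Omega$ with nonempty sets $\cR$ of zero-one rows and $\cC$ of zero-one columns, indexed by $\Omega$, such that the following hold.
\begin{enumerate}
\item $rc=1$ for all $r\in\cR$ and $c\in\cC$.
\item The vectors $\sum_{r\in\cR}r$ and $\sum_{c\in\cC}c$ are strictly positive.
\item The group $K_\Omega$ of integer rows annihilating $\cC$ is generated by differences of elements of $\cR$. The group $K_\Omega^*$ of integer columns annihilated by $\cR$ is generated by differences of elements of $\cC$.
\end{enumerate}
A \emph{morphism} from $\Omega$ to a frame $\Omega'$ is an $\Omega\times\Omega'$ matrix $M$ over $\Z_+$ with $rMc'=1$ for all $r\in\cR$, $c'\in\cC'$. An integer matrix $\Delta$ is \emph{null} if $r\Delta c'=0$ for all such $r,c'$.
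\end{de}

Let $H_\Omega$ be the group generated by $\cR$. It equals $K_\Omega\oplus\Z r$ for any $r\in\cR$, and consists of the integer rows $x$ for which $xc$ does not depend on $c\in\cC$. So $Q_\Omega=\Z^\Omega/H_\Omega$ is free, with dual $K_\Omega^*$. An \emph{adapted basis} of $\Z^\Omega$ consists of a basis of $K_\Omega$, then an element of $\cR$, then a lift of a basis of $Q_\Omega$. In adapted bases, morphisms and null matrices have the respective forms
\[
\begin{pmatrix}*&0&0\\ *&1&0\\ *&*&*\end{pmatrix},\qquad
\begin{pmatrix}*&0&0\\ *&0&0\\ *&*&*\end{pmatrix}.
\]
A product of morphisms is a morphism. For $c\in\cC$ and $r'\in\cR'$, the matrix $cr'$ is a morphism which induces zero on $K_\Omega$ and on $Q_\Omega$. The \emph{trivial} frame has one point.

\begin{lem}\label{null}
Every null matrix is a sum of null matrices $\delta$, each having the property that $cr'+\delta$ is a morphism for some $c\in\cC$ and $r'\in\cR'$.
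\end{lem}

\begin{proof}
Let $e_i$ denote a standard basis row. If $\delta=e_i^T(r''-r')$ with $r',r''\in\cR'$, choose $c$ with $c_i=1$; then $cr'+\delta\ge0$. If $\delta=(\tilde c-c)e_j$ with $c,\tilde c\in\cC$, choose $r'$ with $r'_j=1$; again $cr'+\delta\ge0$.

Now let $\Delta$ be null, and let $\Pi$ be a projection of $\Z^\Omega$ onto $H_\Omega$. The rows of $\Pi\Delta$ lie in $K_{\Omega'}$, and the columns of $(I-\Pi)\Delta$ lie in $K^*_\Omega$. So $\Delta$ is a sum of matrices of the two kinds.
\end{proof}

Let $\Omega_0$ be the frame with $\cR=\{(1,0,0),(0,1,1)\}$ and $\cC=\{(1,1,0)^T,(1,0,1)^T\}$. Here $K_{\Omega_0}=\Z(1,-1,-1)$ and $K^*_{\Omega_0}=\Z(0,1,-1)^T$. The morphisms $cr'+\delta$ in the last proof include endomorphisms of $\Omega_0$ which act on $(K_{\Omega_0},Q_{\Omega_0})$ by each of the four pairs of scalars $(\pm1,0)$, $(0,\pm1)$.

Call a pair of polynomials \emph{attainable} if it equals
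\[
\big(\det(I-tM\,|\,K_\Omega),\ \det(I-tM\,|\,Q_\Omega)\big)
\]
for some endomorphism $M$ of some frame. Fix an integer $p\geq2$, to be specified below, and put $\psi(t)=(1-t^p)/(1-t)$.

\begin{lem}\label{attain}
The pairs $(1,1)$, $(\psi,1)$ and $(1,\psi)$ are attainable. For every $m\ge1$, the set of attainable pairs is closed under coordinatewise multiplication by
\[
(1-t^m,1),\quad(1,1-t^m),\quad(1-t^m,\psi(t^m)),\quad(\psi(t^m),1-t^m).
\]
\end{lem}

\begin{proof}
Transposing a frame and its endomorphism exchanges the two polynomials.

Define the \emph{sum} of frames $\Omega_1,\dots,\Omega_l$ on their disjoint union, with $\cR=\bigcup\cR_i$ and $\cC=\{c_1+\dots+c_l:c_i\in\cC_i\}$. Conditions (1) and (2) are clear. A row $(x_i)$ annihilates $\cC$ exactly when $x_i\in K_{\Omega_i}+n_ir_i$ with $r_i\in\cR_i$ and $\sum n_i=0$. A column $(y_i)$ is annihilated by $\cR$ exactly when each $y_i\in K^*_{\Omega_i}$. So (3) holds, and the groups $H$ and $Q$ of the sum are the direct sums of those of the $\Omega_i$.

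A cyclic permutation of a sum of $p$ trivial frames attains $(\psi,1)$. Suppose $M$ on $\Omega$ attains $(f,g)$ and $M'$ on $\Omega'$ attains $(f',g')$. Take the sum of $\Omega$ and $m$ copies of $\Omega'$. Act by $M$ on $\Omega$, and permute the copies cyclically, using $M'$ at one step and the identity at the others. Computing on $H$ and on $Q$, we see that this attains
\[
\big(f(t)\,(1-t^m)f'(t^m),\ g(t)\,g'(t^m)\big).
\]
Now take $(f',g')=(1,1)$ or $(1,\psi)$, and use the symmetry.
\end{proof}

In particular there are frames with $K_\Omega$ and $Q_\Omega$ both of arbitrarily large rank.

We next distribute $k$ and $q$ over periodic orbits of $\sigma_B$. Factorizations of power series by net traces are familiar from \cite{KOR}. We write $|\gamma|$ for the length of an orbit $\gamma$.

\begin{prop}\label{factorization}
There are a set $\Gamma$ of periodic orbits of $\sigma_B$, containing $O(\mu^n)$ orbits of length $n$, and attainable pairs $(k_\gamma,q_\gamma)$ for $\gamma\in\Gamma$, with the following property. For large $N$ the series
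\[
\kappa_N=k\Big/\prod_{|\gamma|\le N}k_\gamma(t^{|\gamma|}),\qquad
\kappa'_N=q\Big/\prod_{|\gamma|\le N}q_\gamma(t^{|\gamma|})
\]
lie in $\cA$ and are congruent to $1$ modulo $t^{N+1}$, and they tend to $1$ in $\cA$ as $N\to\infty$.
\end{prop}

\begin{proof}
By M\"obius inversion there is a constant $C_0$ such that $\sum_{d|n}|o_d(A')|$ and $\sum_{d|n}|o_d(A'')|$ are at most $C_0\mu^n$. Choose $p$ so that $o_n(A)\ge2C_0\mu^n$ for all $n\ge p$. Write $a=a^+-a^-$ for the decomposition of an integer into its positive and negative parts. Define recursively
\[
a_n=o_n(A')-a^-_{n/p},\qquad b_n=o_n(A'')-b^-_{n/p},
\]
omitting the last terms if $p\nmid n$. Then $|a_n|,|b_n|\le C_0\mu^n$. Comparing exponents of $1-t^n$ gives
\begin{equation}\label{products}
k=\prod_n(1-t^n)^{a_n^+}\psi(t^n)^{a_n^-},\qquad q=\prod_n(1-t^n)^{b_n^+}\psi(t^n)^{b_n^-}.
\end{equation}
These products converge in $\cA$, because $\mu<\theta$. By the choice of $p$,
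\begin{equation}\label{enough}
a_n+b_n+o_n(B)=o_n(A)-a^-_{n/p}-b^-_{n/p}\ge0 .
\end{equation}
If $\tr B^n=0$, then $\tr B^d=0$ for all $d\mid n$, and so $a_n=b_n=0$.

Consider the factors with index $n$ in \eqref{products}. As far as possible, match each factor $\psi(t^n)$ of one product with a factor $1-t^n$ of the other. The number of unmatched factors $\psi(t^n)$ is $(a_n+b_n)^-$, which is at most $o_n(B)$ by \eqref{enough}. Assign each of them to its own orbit of length $n$. Assign the remaining factors of index $n$, if there are any, to a single orbit whose length divides $n$. Such an orbit exists since then $\tr B^n>0$, and we take it of length exactly $n$ whenever $o_n(B)>0$.

Let $\Gamma$ be the set of orbits used. Let $k_\gamma(t^{|\gamma|})$ and $q_\gamma(t^{|\gamma|})$ be the products of the factors of $k$ and of $q$ assigned to $\gamma$. Since $o_n(B)>0$ for large $n$, each orbit receives finitely many factors. At most one of them is an unmatched $\psi(t^{|\gamma|})$. So $(k_\gamma,q_\gamma)$ is attainable by Lemma \ref{attain}. For large $N$, the series $\kappa_N$ and $\kappa_N'$ are the products over $n>N$ in \eqref{products}.
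\end{proof}

\section{Markers}

We need a presentation of $\sigma_B$ in which prescribed orbit lengths appear as loops at separate vertices, and in which there are many other returns.

\begin{lem}\label{markers}
Let $\Gamma$ be a set of periodic orbits of $\sigma_B$ containing $O(\mu^n)$ orbits of length $n$. For every sufficiently large $N$ there is a graph, with matrix $B(t)$ and vertex set $\cV\sqcup\cU$, which presents an SFT conjugate to $\sigma_B$ and has the following properties.
\begin{enumerate}
\item $\cV$ contains distinct vertices $v_0$, $v_1$ and $v_\gamma$ $(\gamma\in\Gamma$, $|\gamma|\le N)$. There is a return $u_\gamma$ of length $|\gamma|$ from $v_\gamma$ to itself.
\item For each $n>N$ there are at least $\theta^n$ returns of length $n$ from $v_0$ to itself.
\item The basis vectors indexed by $\cV$ generate both the cokernel and the column cokernel of $I-B(t)$.
\item There is a primitive subgraph $\cW$, with edges of length $1$, vertices in $\cU$, and spectral radius greater than $\theta$. Each vertex of $\cV$ is joined to $\cW$, and from $\cW$, by a path whose other vertices are in $\cU$.
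\end{enumerate}
\end{lem}

\begin{proof}
We first note that a mixing SFT $\Sigma$ of entropy $h>\log\theta$ contains mixing SFTs of entropy in $(\log\theta,h)$ with no orbit shorter than a given bound. Indeed, fix $\theta<\nu<e^h$, and consider the SFT presented by the $1\times1$ matrix $\lfloor\nu^j\rfloor t^j+t^{j+1}$. Its entropy $\log\nu_j$ tends to $\log\nu$. It has no orbit shorter than $j$, and at most $(j+1)\nu_j^n$ points of period $n$. For large $j$ it embeds in $\Sigma$ by Theorem \ref{known}(1).

\emph{The first marker.} Choose a mixing SFT $\Sigma_1\subset X_B$ of entropy in $(\log\theta,\log\lambda)$. Only the lengths of the orbits in $\Gamma$ matter, so we may assume all but finitely many of them lie in $\Sigma_1$. For each vertex $i$ of the graph of $B$, choose a periodic point which is at $i$ at time $0$. Choose these on distinct orbits outside $\Gamma$, and call their orbits \emph{auxiliary}.

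Finitely many of the orbits chosen so far lie outside $\Sigma_1$. For each, pick a point which begins with a left ray of that orbit and ends with a right ray of $\Sigma_1$, and another point going the opposite way. All these orbits together with $\Sigma_1$ form a proper subshift. Fix a word $w_0$ of $X_B$ which does not occur in it.

Let $\Sigma\subset\Sigma_1$ be a mixing SFT of entropy greater than $\log\theta$. Fix a word $y$ of $\Sigma$ with $|y|\ge|w_0|$. Fix words $w'y$ and $yw''$ of $X_B$ which contain $w_0$ exactly once, as a prefix and as a suffix respectively. If $u$ is a word of $\Sigma$ beginning and ending with $y$, then $w'uw''$ contains $w_0$ only at its two ends. Call these words \emph{$\Sigma$-loops}. For all large $n$ there are at least $\theta^n$ $\Sigma$-loops of length $n+|w_0|$. Let $N$ be any integer such that this holds for $\Sigma_1$ and all $n>N$.

\emph{The other markers.} Let $\Gamma'$ consist of the auxiliary orbits and the orbits in $\Gamma$ of length at most $N$. Choose a mixing SFT $\Sigma_2\subset\Sigma_1$ disjoint from these orbits, of entropy greater than $\log\theta$. Choose $N_2$ so that the count of loops holds for $\Sigma_2$ when $n>N_2$. Since $\Sigma_1$ is a mixing SFT, for each $\gamma\in\Gamma'$ there is a point omitting $w_0$ which begins with a left ray of $\gamma$ and ends with a right ray of $\Sigma_2$, and another going the opposite way. Fix these \emph{connecting points}.

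Let $m>N_2+|w_0|$ be a common multiple of the lengths of the orbits in $\Gamma'$. Let $w_\gamma$ be the word in coordinates $[0,m)$ of a point of $\gamma$, using the chosen point if $\gamma$ is auxiliary. If $m$ is large, then $w_\gamma$ occurs only once per period in $\gamma$. It also does not occur in $\Sigma_2$, in a $\Sigma_2$-loop, in another orbit of $\Gamma'$, or in a connecting point of another orbit. Call $w_0$ and the $w_\gamma$ \emph{markers}. No marker is a subword of another.

\emph{The graph.} We use the string matching automaton of \cite{AC}. Its vertices are the prefixes of markers, together with the empty path at each vertex of the graph of $B$. For each such word $x$ and each edge $e$ which can follow $x$, there is an edge labeled $e$ from $x$ to the longest suffix of $xe$ which is a vertex. By induction, the path from $x$ labeled $u$ ends at the longest suffix of $xu$ which is a vertex. If $|u|\ge m$, this does not depend on $x$. So the labeling is a conjugacy onto $X_B$. The path ends at a marker exactly when $xu$ ends with that marker.

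Let $\cV$ be the set of markers, with $v_0=w_0$, $v_\gamma=w_\gamma$, and $v_1$ the marker of an auxiliary orbit. Then (1) holds. For (2), use $\Sigma_1$-loops if $n\le N_2$, as these are shorter than $m$, and use $\Sigma_2$-loops otherwise. For (4), let $\cW$ consist of the edges traversed by points of $\Sigma_2$. It is primitive because $\Sigma_2$ is mixing. The required paths come from long $\Sigma_2$-loops, and from the connecting points, cut at the last or first occurrence of $w_\gamma$.

For (3), let $\tilde B$ be the adjacency matrix of the automaton. In the cokernel, $e_x=t^me_x\tilde B^m$, which depends only on the terminal vertex of the word $x$. Every vertex $i$ is the terminal vertex of an auxiliary marker, so the markers generate. For columns, let $f_i$ be $t^m$ times the sum of the $e_x^T$ over the $x$ with terminal vertex $i$. In the column cokernel, $e_x^T=t^m\tilde B^me_x^T=\sum_uf_{i(u)}$. Here $u$ ranges over the words of length $m$ leading to $x$, and $i(u)$ is the initial vertex of $u$. If $x$ is the auxiliary marker which starts at $i$, this says $e_x^T=f_i$. So again the markers generate.
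\end{proof}

\section{Realizing a subquotient}\label{secRealize}

\begin{lem}\label{density}
Every $W\in\SL_m(\cA)$ with $W(0)=I$ is a limit of matrices in $\SL_m(\Z[t])$.
\end{lem}

\begin{proof}
For $j\geq1$ let $\cG_j$ be the group of matrices in $\SL_m(\cA_\R)$ congruent to $I$ modulo $t^j$. There is a $\delta\in(0,1)$, independent of $j$, with the following property. Each $W\in\cG_j$ with $\|W-I\|<\delta$ is a product of a bounded number of elementary matrices $e_{ab}(f)$, where $\|f\|$ is bounded and $f$ is congruent to an integer modulo $t^j$. This follows from Gaussian elimination and the identity
\[
\operatorname{diag}(u,u^{-1})=e_{12}(u)e_{21}(-u^{-1})e_{12}(u)e_{12}(-1)e_{21}(1)e_{12}(-1).
\]
By rounding coefficients and truncating, replace each $f$ by an integer polynomial congruent to $f$ modulo $t^j$ and within $\sum_{n\ge j}\theta^{-n}$ of it. We obtain
\begin{equation}\label{near}
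W=gE,\qquad E\in\SL_m(\Z[t])\cap\cG_j,\qquad\|g-I\|\le\epsilon_j,
\end{equation}
where $\epsilon_j\to0$ does not depend on $W$.

Suppose $\epsilon_j<\delta/4$. We claim that every $W\in\cG_j$ has the form \eqref{near}. The path $W(ct)$, $0\le c\le1$, is continuous in $\cG_j$. So there are $I=W_0,W_1,\dots,W_l=W$ in $\cG_j$ with $\|W_{i+1}W_i^{-1}-I\|<\delta/4$. If $W_i=gE$ as in \eqref{near}, then $W_{i+1}E^{-1}=(W_{i+1}W_i^{-1})g$ is within $\delta$ of $I$. Hence $W_{i+1}$ also has the form \eqref{near}, and the claim follows.

Now let $W$ be as in the lemma. By Gaussian elimination it is a product of elementary matrices over $\Z[[t]]$. Truncating these gives $E\in\SL_m(\Z[t])$ with $WE^{-1}\in\cG_j$. By the claim, $W=g_jE_j$ with $E_j\in\SL_m(\Z[t])$ and $g_j\to I$. So $E_j\to W$.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{criterion}]
Take $\Gamma$ from Proposition \ref{factorization}. Fix $N$ so large that Lemma \ref{markers} applies and $\kappa=\kappa_N$, $\kappa'=\kappa'_N$ satisfy $\|\kappa-1\|+\|\kappa'-1\|\le1$. Take the graph of Lemma \ref{markers}, and give each vertex $v$ a frame $(\Omega_v,\cR_v,\cC_v)$ as follows.
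\begin{itemize}
\item At $v_\gamma$, use a frame with an endomorphism $M_\gamma$ attaining $(k_\gamma,q_\gamma)$.
\item At $v_0$, use $\Omega_0$.
\item At $v_1$, use a frame whose groups $K$ and $Q$ have ranks at least the sizes of $A'$ and $A''$.
\item At all other vertices, use the trivial frame.
\end{itemize}
We will label each edge $e:v\to w$ by a morphism $M_e$ from $\Omega_v$ to $\Omega_w$. The label of a path is the product of the labels of its edges. The \emph{lifted graph} has vertex set $\bigsqcup_v\Omega_v$, and has $M_e(i,j)$ edges of length $|e|$ from $i$ to $j$ lying over $e$.

\emph{Step 1: initial labels.} Apply a forward expansion of large order, and then a backward one. By Lemma \ref{markers}(4), each $v\in\cV$ then has at least $|\cC_v|$ edges to $\cW$ and at least $|\cR_v|$ edges from $\cW$. Properties (1) and (2) persist, since the returns are unchanged. So does (3): the operation \eqref{expansion} preserves the row space, and fixes the columns supported on $\cV$. We keep the name $B(t)$ for the matrix, and put $D=I-B(t)$.

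Label each edge $v\to w$ by some $cr$, with $c\in\cC_v$ and $r\in\cR_w$. Do this so that for $v\in\cV$, every $c\in\cC_v$ labels an edge from $v$ to $\cW$, and every $r\in\cR_v$ labels an edge from $\cW$ to $v$. Then every return has a label of the form $cr$. There is a $\theta_1>\theta$ such that, for all large $n$ and all $v,w\in\cV$, $c\in\cC_v$, $r\in\cR_w$,
\begin{equation}\label{abundance}
\text{at least $\theta_1^n$ returns from $v$ to $w$ have length $n$ and label $cr$.}
\end{equation}
Let $C_0(t)$ be the matrix of the lifted graph. Fix adapted bases, and list first the basis vectors of all the $K_{\Omega_v}$, then the middle vectors, then the rest. In this basis,
\[
I-C_0=\begin{pmatrix}I&0&0\\ *&D&0\\ *&*&I\end{pmatrix}.
\]
Norms will be computed in this basis.

\emph{Step 2: long returns.} Call a constant matrix \emph{admissible} if its $(v,w)$ block is null for $v,w\in\cV$, and is zero otherwise. Apply Lemma \ref{null} to a basis of the group of admissible matrices and its negatives. It follows that an admissible $\Delta$ is a sum of $O(\|\Delta\|)$ matrices $\delta$ as in that lemma, each supported in one block. For each $\delta$ we can take a separate return labeled $cr$ and relabel it $cr+\delta$. By \eqref{abundance}, there is therefore an $n_0>N$ with the following property.
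\begin{quote}
If $n\ge n_0$ and $\Delta$ is admissible with $\|\Delta\|\le2\theta^n$, then the returns of length $n$ can be relabeled by morphisms so that the sum of their labels changes by $\Delta$.
\end{quote}
For now, relabeling is only an assignment of new matrices to finitely many returns. In Step 5 these returns will become edges.

\emph{Step 3: short returns.} Relabel each $u_\gamma$ by $M_\gamma$. For $N<n<n_0$, the coefficients of $t^n$ in $\kappa$ and $\kappa'$ have absolute values summing to at most $\theta^n$. Use that many returns of length $n$ at $v_0$. Relabel them by endomorphisms of $\Omega_0$ of types $(\pm1,0)$ and $(0,\pm1)$, so that the total actions on $K_{\Omega_0}$ and $Q_{\Omega_0}$ are the negatives of these two coefficients.

Let $\Delta_1$ be the sum, over the returns $u$ just relabeled, of $t^{|u|}$ times the change in label. Then
\[
T_1:=I-C_0-\Delta_1=\begin{pmatrix}P_1&0&0\\X_1&D&0\\Z_1&Y_1&S_1\end{pmatrix},
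\]
with $P_1$ and $S_1$ block diagonal. Their entries at $v_0$ are the truncations of $\kappa$ and $\kappa'$ below degree $n_0$. Replace these two entries by $\kappa$ and $\kappa'$, and call the results $P_\infty$, $S_\infty$ and $T_\infty$. Then $T_\infty-T_1$ is divisible by $t^{n_0}$ and has norm at most $1$. Also $P_\infty(0)=I$ and $S_\infty(0)=I$, and by Proposition \ref{factorization},
\[
\det P_\infty=k,\qquad\det S_\infty=q .
\]

\emph{Step 4: a presentation of $G_A$ near $T_\infty$.} Let $P=(I-tA')\oplus I$ and $S=(I-tA'')\oplus I$, with the sizes of $P_1$ and $S_1$. This is possible by the choice of frame at $v_1$. The module $G_A$ has a filtration with successive quotients $\cok P$, $\cok D$ and $\cok S$. Lifting generators and relations gives $G_A\cong\cok T$ for some polynomial matrix
\[
T=\begin{pmatrix}P&0&0\\X&D&0\\Z&Y&S\end{pmatrix}.
\]
We modify $T$ by invertible block row and column operations over $\Z[t]$.

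First, the operations $X\mapsto X+DX'$ and $Y\mapsto Y+Y'D$ change no other block except $Z$. By Lemma \ref{markers}(3), we can use them to make $X$ agree with $X_1$ in the rows indexed by $\cU$, and $Y$ agree with $Y_1$ in the columns indexed by $\cU$.

Next, apply Lemma \ref{density} to $P_\infty P^{-1}$ and $S^{-1}S_\infty$. Multiplying the first block row and the last block column by matrices in $\SL(\Z[t])$, we bring $P$ and $S$ as close as we like to $P_\infty$ and $S_\infty$. They remain invertible over $\cA$.

Finally, use the operations $X\mapsto X+X'P$, $Y\mapsto Y+SY'$ and $Z\mapsto Z+Z'P$, each of which changes only one block. Take $X'$, $Y'$, $Z'$ to be long truncations of
\[
(X_1-X)P^{-1},\qquad S^{-1}(Y_1-Y),\qquad(Z_1-Z)P^{-1}.
\]
This brings $X,Y,Z$ as close as we like to $X_1,Y_1,Z_1$, and preserves the agreement on $\cU$.

We may thus assume $\|T-T_\infty\|<\theta^{-n_0}$. Then $\Delta_2=T_1-T$ is a polynomial matrix with admissible coefficients, is divisible by $t^{n_0}$, and has norm at most $2$. By Step 2, we can realize $\Delta_2$ by relabeling finitely many returns of length at least $n_0$.

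\emph{Step 5: the extension.} Apply a forward expansion of order so large that every relabeled return becomes an edge. Give these edges their new labels. Give every other edge the initial label of the path it represents. Let $C(t)$ be the matrix of the lifted graph. Formula \eqref{expansion} holds for lifted matrices, and $\Delta_1+\Delta_2$ is supported over $\cV\times\cV$. So for some polynomial matrix $\hat J$,
\[
I-C=\begin{pmatrix}I&\hat J\\0&I\end{pmatrix}(I-C_0-\Delta_1-\Delta_2).
\]
Hence $\cok(I-C)\cong\cok T\cong G_A$.

The label of any path is a morphism, so it is nonzero. Thus every finite path lifts, and by compactness the SFT presented by $C$ factors onto $\sigma_B$.

It remains to see that this SFT is mixing. For large $n$, \eqref{abundance} still holds, and $\sum_{c,r}cr$ is strictly positive. So any two vertices over $\cV$ are joined by paths of every large length. Suppose a vertex in $\cU$ lies on a bi-infinite path. Since $\sigma_B$ is irreducible, that vertex is joined to and from $\cV$ in the base graph, and these paths lift because its frame is trivial. So the SFT is mixing.

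This SFT has dimension module $G_A$, hence the same entropy and periodic point counts as $\sigma_A$. By Theorem \ref{known}(3) it is a factor of $\sigma_A$. Therefore so is $\sigma_B$.
\end{proof}

\section{The arithmetic of subquotients}\label{secArithmetic}

In this section we prove Theorem \ref{subquotient}. We drop Standing notation \ref{standingnotation}.

Put $V=G_A\otimes\Q$ and $W=G_B\otimes\Q$. Up to isomorphism there are finitely many $\Q[s]$-modules with characteristic polynomial $\chi$, and we can list them. So it suffices to fix one, $E$, and to decide whether there is an $H$ with $H\otimes\Q\cong E$. We may assume that $E$ embeds in $V$ and maps onto $W$, since this is necessary and can be read from the rational canonical forms.

\begin{de}
A \emph{link} is a pair of $\Q[s]$-module maps $(\iota,\pi)$, with $\iota:E\to V$ injective and $\pi:E\to W$ surjective. It is \emph{integral} if $\pi(\iota^{-1}G_A)=G_B$. Links over $\Q_p$ are defined by extending scalars. Such a link is integral if $\pi(\iota^{-1}(G_A\otimes\Z_p))=G_B\otimes\Z_p$.
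\end{de}

The required $H$ exists if and only if there is an integral link; take $H=G_A\cap\iota(E)$. Since $\Z_p$ is flat over $\Z$, a link is integral if and only if it is integral over every $\Q_p$.

\begin{lem}\label{open}
Among links over $\Q_p$, integrality is an open condition. It is expressed by a computable first order formula over the valued field $\Q_p$.
\end{lem}

\begin{proof}
Split $V\otimes\Q_p=V^{<}\oplus V^{=}$ according to whether the eigenvalues of $s$ have absolute value less than $1$ or equal to $1$. Do the same for $E$ and $W$. Links respect these splittings. The $s$-invariant lattice $\Lambda_A\otimes\Z_p$ also splits, by Hensel's lemma. Therefore
\[
G_A\otimes\Z_p=V^<+\Lambda_A\otimes\Z_p ,
\]
which is the direct sum of $V^<$ and a lattice in $V^=$. The same holds for $G_B$.

So integrality is a condition on lattices in the second summands. The preimage of a lattice under an injective linear map is locally constant in the map. So is the image of a lattice under a surjective linear map. This proves openness. For the second assertion, note that $x\in V^<$ if and only if $f(s)x=0$ for some monic $f$ of degree $\dim V$ whose other coefficients lie in $p\Z_p$.
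\end{proof}

\subsection*{Coordinates}
Write $s=s_0+z$ on $V$, with $s_0$ semisimple, $z$ nilpotent, and both polynomials in $s$. Then $F=\Q[s_0]$ is a product of number fields $F_j$, and $\Q[s]=F[z]$. The spaces $V,E,W$ and all links split over the index $j$. For each $j$, compute decompositions into cyclic modules
\[
V_j=\bigoplus_iF_j[z]e_i,\qquad E_j=\bigoplus_iF_j[z]h_i,\qquad W_j=\bigoplus_iF_j[z]f_i,
\]
where $e_i,h_i,f_i$ have annihilators $(z^{\alpha_i}),(z^{\eta_i}),(z^{\beta_i})$. We take the three sequences nonincreasing, and extend them by zeros. We suppress their dependence on $j$. By our assumption on $E$,
\[
\alpha_i\ge\eta_i\ge\beta_i\qquad\text{for all }i .
\]

Let $\cO_j$ be the ring of integers of $F_j$ with $s_0$ inverted, and put $\cO=\prod_j\cO_j$. Let $V_\cO$ and $W_\cO$ be the $\cO[z]$-spans of the $e_i$ and of the $f_i$. We use similar notation for spans over other rings. We can compute an integer $N>1$, divisible by the norm of $s_0$, such that
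\begin{equation}\label{commensurable}
NV_\cO\subset G_A\subset N^{-1}V_\cO,\qquad NW_\cO\subset G_B\subset N^{-1}W_\cO .
\end{equation}
Indeed, let $\Lambda$ be the span of the $z^ne_i$ over the integers of $F$. This is an $s$-invariant lattice. Since $s^{-1}\in\Z[z,s_0^{-1}]$ and $s_0^{-1}\in\Z[z,s^{-1}]$, we have $V_\cO=\bigcup_ks^{-k}\Lambda$. So it is enough that $N\Lambda\subset\Lambda_A\subset N^{-1}\Lambda$, and likewise for $W$.

A link over $\Q_p$ has a component over each completion $F_{j,\fp}$ with $\fp\mid p$. Let $\fo$ be the valuation ring of that completion. If $p\nmid N$, then by \eqref{commensurable} the link is integral exactly when each component satisfies $\pi(\iota^{-1}V_\fo)=W_\fo$. We then say the component is \emph{integral at $\fp$}. For $p\mid N$ the components interact, and we will use only Lemma \ref{open}.

Fix $j$, and work over $F_j$ or one of its completions. Module maps $\iota,\pi$ have the form
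\[
\iota(h_k)=\sum_i\iota_{ki}(z)\,z^{(\alpha_i-\eta_k)^+}e_i,\qquad
\pi(h_k)=\sum_i\pi_{ki}(z)\,z^{(\beta_i-\eta_k)^+}f_i ,
\]
where $n^+=\max(n,0)$. The polynomials $\iota_{ki}$ and $\pi_{ki}$ have degrees less than $\min(\alpha_i,\eta_k)$ and $\min(\beta_i,\eta_k)$ respectively. Their coefficients are free coordinates.

Let $\iota^0$ be the matrix of the map induced by $\iota$ on the kernels of $z$. Let $\pi^0$ be the matrix of the map induced by $\pi$ on the cokernels of $z$. Explicitly,
\[
\iota^0_{ki}=\begin{cases}\iota_{ki}(0)&\alpha_i\ge\eta_k\\0&\text{otherwise,}\end{cases}
\qquad
\pi^0_{ki}=\begin{cases}\pi_{ki}(0)&\eta_k\ge\beta_i\\0&\text{otherwise,}\end{cases}
\]
with indices ranging over the nonzero generators. Over any field, $\iota$ is injective if and only if $\iota^0$ has independent rows, and $\pi$ is surjective if and only if $\pi^0$ has independent columns. Let $a_m$ and $b_m$ be the leading $m\times m$ minors of $\iota^0$ and $\pi^0$.

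\begin{de}
An index $m\ge1$ is \emph{$\iota$-tight} if $\eta_m>\alpha_{m+1}$, and \emph{$\pi$-tight} if $\beta_m>\eta_{m+1}$. It is \emph{critical} if it is both. A critical index is \emph{rigid} if $\beta_m>\alpha_{m+1}$, and \emph{flexible} otherwise.
\end{de}

If $m$ is $\iota$-tight, the first $m$ rows of $\iota^0$ vanish beyond column $m$, so $a_m\ne0$ for every link. Likewise $b_m\neq0$ if $m$ is $\pi$-tight. For critical $m$ we define the \emph{invariant}
\[
u_m=a_m/b_m .
\]
We will use two kinds of rescaling.
\begin{enumerate}
\item[(R1)] Precompose $\iota$ and $\pi$ with $h_i\mapsto c_ih_i$. This multiplies both $a_m$ and $b_m$ by $c_1\cdots c_m$, and does not affect integrality.
\item[(R2)] Postcompose $\iota$ with $e_i\mapsto(\epsilon_i/\epsilon_{i-1})e_i$, where $\epsilon_0=1$. This multiplies each $u_m$ by $\epsilon_m$.
\end{enumerate}

\subsection*{Rigid and flexible invariants}

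\begin{prop}\label{rigid}
For an integral link over $\Q$ and a rigid index $m$, both $u_m$ and $u_m^{-1}$ lie in $N^{-2m}\cO_j$.
\end{prop}

\begin{proof}
By \eqref{commensurable}, for $k\le m$ there is $g_k\in E_j$ with $\pi(g_k)=f_k$ and $\iota(g_k)\in N^{-2}V_\cO$. Write
\[
g_k=\sum_lc_{kl}(z)h_l,\qquad\iota(g_k)=\sum_iR_{ki}(z)e_i,\qquad R_{ki}\in N^{-2}\cO_j[z].
\]
Let $c$ and $R$ denote the leading $m\times m$ blocks. Write $z^\alpha$ for the matrix $\operatorname{diag}(z^{\alpha_1},\dots,z^{\alpha_m})$, and define $z^\eta$ and $z^\beta$ in the same way. We compute with Laurent series in $z$. The symbol $O(z^n)$ denotes a matrix or series with entries in $z^nF_j[[z]]$.

Since $m$ is $\pi$-tight, $c(0)$ is the inverse of the leading block of $\pi^0$. Let $J$ be the $m\times m$ matrix with $J_{li}=\iota_{li}(z)z^{(\eta_l-\alpha_i)^+}$. Then $J(0)$ is the leading block of $\iota^0$, and
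\[
Rz^{-\alpha}=c\,z^{-\eta}J+O(z^{-\alpha_{m+1}}).
\]
The error term accounts for the $h_l$ with $l>m$, which have $\eta_l\le\alpha_{m+1}$, and for the ambiguity of $R_{ki}$ modulo $z^{\alpha_i}$. As $\eta_m>\alpha_{m+1}$, we get $z^\eta c^{-1}Rz^{-\alpha}=J+O(z)$. So the lowest nonzero coefficient of $\det R$ is $a_m/b_m=u_m$. Therefore $u_m\in N^{-2m}\cO_j$.

For the inverse, let $L=E_j\cap\iota^{-1}V_\cO$. By \eqref{commensurable}, $\pi(L)\subset N^{-2}W_\cO$. Since $\cO_j$ is a Dedekind domain, $\iota(L)$ is a direct summand of the $\cO_j$-module $V_j\cap V_\cO$. For $l\le m$, let $\phi_l:W_j\to F_j$ give the coefficient of $z^{\beta_l-1}f_l$. Then there is an $F_j$-linear functional $\psi_l$ on $V_j$ with $\psi_l\iota=\phi_l\pi$ and $\psi_l(V_j\cap V_\cO)\subset N^{-2}\cO_j$. Put
\[
\Psi_l(x)=\sum_{n\ge0}\psi_l(z^nx)\,z^{-n-1}.
\]
Modulo $F_j[z]$, the map $\Psi_l$ is $F_j[z]$-linear. We have $\Psi_l(e_i)=z^{-\alpha_i}S_{il}(z)$ with $S_{il}\in N^{-2}\cO_j[z]$. Also $\Psi_l(\iota g_k)=\delta_{kl}z^{-\beta_l}$. Hence
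\[
\sum_iR_{ki}\,z^{-\alpha_i}S_{il}\equiv\delta_{kl}\,z^{-\beta_l}\pmod{F_j[z]} .
\]
Let $S$ be the leading $m\times m$ block. Separating the terms with $i>m$, and using $\beta_m>\alpha_{m+1}$, we obtain
\[
Rz^{-\alpha}S=z^{-\beta}+O(z^{-\alpha_{m+1}})=z^{-\beta}(I+O(z)).
\]
So the lowest nonzero coefficients of $\det R$ and $\det S$ have product $1$. Therefore $u_m^{-1}\in N^{-2m}\cO_j$.
\end{proof}

A flexible invariant need not be a unit. The reason is that the Jordan type of $H$ can change modulo $\fp$, with two adjacent blocks of $W$ exchanging the blocks of $V$ from which they come.

\begin{prop}\label{flexible}
Let $\fp\nmid N$ be a prime of $F_j$, let $m$ be flexible, and let $a\in\fo$ be nonzero. There is a link over $F_{j,\fp}$, integral at $\fp$, with $u_m=a$ and with every other invariant equal to a prescribed unit of $\fo$.
\end{prop}

\begin{proof}
Flexibility means that
\[
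\alpha_m\ge\eta_m>\alpha_{m+1}\ge\beta_m>\eta_{m+1}\ge\beta_{m+1}.
\]
For $i\ne m,m+1$, set $\iota(h_i)=z^{\alpha_i-\eta_i}e_i$ and $\pi(h_i)=f_i$. Put $x_n=z^{\alpha_m-n}e_m$, $y_n=z^{\alpha_{m+1}-n}e_{m+1}$ and $d=\beta_m-\eta_{m+1}>0$. Define
\begin{align*}
\iota(h_m)&=a\,x_{\eta_m}+y_{\beta_m}, & \pi(h_m)&=f_m,\\
\iota(h_{m+1})&=-a^{-1}y_{\eta_{m+1}}, & \pi(h_{m+1})&=f_{m+1}-a^{-1}z^df_m .
\end{align*}
These define module maps. (If $\eta_{m+1}=0$, all terms in the second line are zero.) The matrices $\iota^0$ and $\pi^0$ are diagonal. Their diagonal entries are $1$, except that $\iota^0$ has $a$ in row $m$, and $-a^{-1}$ in row $m+1$ if that row is present. So this is a link with $u_m=a$, and its other invariants are $\pm1$.

To check integrality we need only consider the blocks $m$ and $m+1$. Put $g=h_{m+1}+a^{-1}z^dh_m$ and $\ell=\eta_m-d$. Then $\iota(g)=x_\ell$ and $\pi(g)=f_{m+1}$. Consider the $\beta_m+\ell=\eta_m+\eta_{m+1}$ vectors
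\[
z^nh_m\quad(0\le n<\beta_m),\qquad z^ng\quad(0\le n<\ell).
\]
Their images under $\iota$ are $ax_{\eta_m-n}+y_{\beta_m-n}$ and $x_{\ell-n}$. These lie in $V_\fo$ and are independent modulo $\fp$. So the vectors form an $\fo$-basis for the part of $\iota^{-1}V_\fo$ in these blocks. Since $\ell>\eta_{m+1}\ge\beta_{m+1}$, their images under $\pi$ span $\fo[z]f_m\oplus\fo[z]f_{m+1}$. Thus the link is integral at $\fp$. Finally, (R2) with units $\epsilon_i$ adjusts the other invariants and preserves integrality.
\end{proof}

\subsection*{From local to global}
Let $\Sigma$ be a finite nonempty set of primes of a number field $F_j$. Let $\cO_\Sigma$ be the ring of elements which are integral outside $\Sigma$. By the Chinese remainder theorem $\cO_\Sigma$ is dense in $\prod_{\fp\in\Sigma}F_{j,\fp}$. Hence so is every coset of a nonzero ideal of $\cO_\Sigma$. In particular, pairs which generate the unit ideal are dense: first choose $x\neq0$, and then $y\equiv1\pmod x$. The next lemma is an elementary form of strong approximation.

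\begin{lem}\label{staircase}
Fix integers $n_1\le\dots\le n_r\le n$ with $n_k\ge k$. Consider $r\times n$ matrices whose $k$th row vanishes beyond column $n_k$, for each $k$. Suppose we are given such a matrix of rank $r$ over $F_{j,\fp}$, for each $\fp\in\Sigma$. Suppose that whenever $n_m=m$, their leading $m\times m$ minors all equal one unit $d_m$ of $\cO_\Sigma$. Then they can be simultaneously approximated, arbitrarily well, by such a matrix over $\cO_\Sigma$ which has rank $r$ modulo every maximal ideal.
\end{lem}

\begin{proof}
By induction, approximate the first $r-1$ rows. The new rows span a free direct summand of $\cO_\Sigma^{n_r}$. A stably free module over a Dedekind domain is free, so they extend to a basis. Express the given last rows in that basis. We must approximate them so that their last $n_r-r+1$ coordinates generate the unit ideal.

If $n_r>r$, this is possible by the remark above. Suppose $n_r=r$. If the first $r-1$ rows were approximated closely enough, we can multiply each given last row by a scalar close to $1$ so that the $r\times r$ minor is again $d_r$. The last coordinate is then $d_r$ divided by the determinant of the basis. This is a unit of $\cO_\Sigma$, independent of $\fp$. Keep it, and approximate the other coordinates.
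\end{proof}

\begin{thm}\label{localglobal}
Suppose that for each $j$ and each rigid $m$ we are given a unit $\bar u_m$ of $\cO_j[1/N]$. Suppose that for each prime $p\mid N$ there is an integral link over $\Q_p$ with $u_m=\bar u_m$ for all $j$ and all rigid $m$. Then there is an integral link over $\Q$.
\end{thm}

\begin{proof}
For each $j$ and each flexible $m$, choose a nonzero $\bar u_m\in\cO_j[1/N]$ close to the invariant $u_m$ of the given links at all primes over $N$. Choose these in turn, each congruent to $1$ modulo the product of the earlier ones for the same $j$. Then they are pairwise coprime in $\cO_j[1/N]$. Apply (R2) to the given links with factors close to $1$. By Lemma \ref{open} they remain integral, and we may assume that $u_m=\bar u_m$ for all critical $m$.

Let $\Sigma_j$ be the set of primes of $F_j$ which divide $N$ or one of the flexible $\bar u_m$. Each $\fp\in\Sigma_j$ not dividing $N$ divides just one $\bar u_m$. So Proposition \ref{flexible} gives a link, integral at $\fp$, with $u_m=\bar u_m$ for all critical $m$. We now have a link over $F_{j,\fp}$ for every $\fp\in\Sigma_j$. They have the same invariants $\bar u_m$, and these are units of $\cO_{\Sigma_j}$.

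Use (R1) at each $\fp\in\Sigma_j$ to arrange that $b_m=1$ for each $\pi$-tight $m$, and that $a_m=1$ for each $m$ which is $\iota$-tight but not $\pi$-tight. Then $a_m=\bar u_m$ for the remaining $\iota$-tight $m$.

Apply Lemma \ref{staircase} to the matrices $\iota^0$, with $n_k=\#\{i:\alpha_i\ge\eta_k\}$. Here $n_m=m$ exactly when $m$ is $\iota$-tight. Apply it also to the transposes of the matrices $\pi^0$, with $n_i=\#\{k:\eta_k\ge\beta_i\}$. Here $n_m=m$ exactly when $m$ is $\pi$-tight. Approximate all other coordinates of $\iota$ and $\pi$ by elements of $\cO_{\Sigma_j}$. Doing this for every $j$ gives a link over $\Q$.

Let $\fp\notin\Sigma_j$. Then $\iota$ and $\pi$ have coordinates in $\fo$, and modulo $\fp$ they are injective and surjective respectively. So $\iota^{-1}V_\fo=E_\fo$ and $\pi(E_\fo)=W_\fo$, and the link is integral at $\fp$. If the approximations are close enough, it is also integral at the primes of $\Sigma_j$ not dividing $N$, by local constancy of lattices, and over $\Q_p$ for $p\mid N$, by Lemma \ref{open}. So it is integral over every $\Q_p$, and hence integral.
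\end{proof}

\begin{proof}[Proof of Theorem \ref{subquotient}]
Fix $E$ as above. Let $U_j$ be the group of units of $\cO_j$ congruent to $1$ modulo $N^2\cO_j$. It has finite index in $\cO_j^\times$. A rescaling (R2) with all $\epsilon_i\in U_j$ is an automorphism $g$ of $V$ with $(g^{\pm1}-1)V_\cO\subset N^2V_\cO$. By \eqref{commensurable} it preserves $G_A$. So it carries integral links to integral links, and multiplies the rigid invariants by arbitrary elements of $U_j$.

The elements $u\in F_j^\times$ with $u^{\pm1}\in N^{-2m}\cO_j$ are units of $\cO_j[1/N]$, and they generate only finitely many fractional ideals of $\cO_j$. So they form finitely many cosets of $U_j$. From the class group and unit group of $F_j$ we can compute representatives for these cosets. Let $\mathcal L$ be the finite list of tuples $(\bar u_m)$, indexed by all $j$ and all rigid $m$, made from these representatives. (If there is no rigid index, $\mathcal L$ consists of the empty tuple.)

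By Proposition \ref{rigid}, if there is an integral link, then there is one whose rigid invariants form a tuple in $\mathcal L$. By Theorem \ref{localglobal}, there is therefore an integral link if and only if some tuple in $\mathcal L$ has the following property.
\begin{quote}
For each $p\mid N$ there is an integral link over $\Q_p$ with $a_m=\bar u_mb_m$, for all $j$ and all rigid $m$.
\end{quote}
In rational bases, these equations are polynomial equations over $\Q$ in the entries of $\iota$ and $\pi$. By Lemma \ref{open}, the property is a finite conjunction of first order sentences over the fields $\Q_p$. So it is decidable.
\end{proof}

\begin{rem}\label{infinitely}
The smallest flexible case is $\alpha=(2,1)$, $\eta=(2)$, $\beta=(1)$. Take $s=1+z$, $G_A=\Z[z]e_1\oplus\Z e_2$ and $G_B=\Z$. For each $a\ge1$, the span $H_a$ of $ae_1+e_2$ and $ze_1$ is a closed submodule which maps onto $G_B$. No two of these are isomorphic, since $H_a/zH_a\cong\Z\oplus\Z/a$.

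The condition on rigid invariants cannot be dropped from Theorem \ref{localglobal}. Two ideals of a maximal order $\Z[s]$, with $s$ a unit, are isomorphic over every $\Z_p$, whatever their ideal classes.
\end{rem}

\section{The factor problem for irreducible SFTs}\label{secMain}

\begin{proof}[Proof of Theorem \ref{main}]
Let $A$ and $B$ have periods $p_A$ and $p_B$. A factor map can exist only if $p_B\mid p_A$, so assume this. Let $X$ and $Y$ be cyclic classes of $X_A$ and $X_B$, each with the $p_A$th power of the shift. They are mixing SFTs, given by computable primitive diagonal blocks of $A^{p_A}$ and $B^{p_A}$.

We claim that $\sigma_B$ is a factor of $\sigma_A$ if and only if $Y$ is a factor of $X$. A factor map $\phi:X\to Y$ extends by the rule $\sigma^ix\mapsto\sigma^i\phi(x)$. Conversely, let $\phi:X_A\to X_B$ be a factor map. The mixing system $\phi(X)$ lies in one cyclic class, and after composing with a power of the shift we may assume it lies in $Y$. Then $Y$ is a finite union of shifts of $\phi(X)$, each closed and invariant under $\sigma^{p_A}$. One of them contains a transitive point of $Y$, and it follows that $\phi(X)=Y$.

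So we may assume $A$ and $B$ are primitive. Their spectral radii are algebraic numbers, which we can compare. The set of $n$ with $\tr B^n=0$ is finite and computable. If $\lambda_A<\lambda_B$, there is no factor map. If $\lambda_A>\lambda_B$, Theorem \ref{known}(2) gives a finite test.

Suppose $\lambda_A=\lambda_B$. The characteristic polynomial $\chi$ of $s$ on a closed submodule $H$ is one of the finitely many monic integer divisors of the characteristic polynomial of $A$. Whether \eqref{trace} holds depends only on $\chi$, and is a finite check. Run the algorithm of Theorem \ref{subquotient} for each $\chi$ which passes this check. By Theorem \ref{criterion}, $\sigma_B$ is a factor of $\sigma_A$ exactly when one of the answers is yes.
\end{proof}

\begin{cor}\label{corollary}
The following problems are decidable.
\begin{enumerate}
\item Given primitive $A$ and $B$, is $\sigma_B$ an eventual factor of $\sigma_A$?
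\item Given an irreducible $A$ and an irreducible sofic shift $Y$ of almost finite type, is $Y$ a factor of $\sigma_A$?
\end{enumerate}
\end{cor}

\begin{proof}
(1) For large $n$, all powers of $B^n$ have positive trace. So the answer is yes if $\lambda_A>\lambda_B$, and no if $\lambda_A<\lambda_B$. If $\lambda_A=\lambda_B$, the answer is yes exactly when $G_B$ is a quotient of a closed submodule of $G_A$ (compare \cite{KMT}), and Theorem \ref{subquotient} decides this.

To see the equivalence, note that $G_{A^n}$ is $G_A$ with $s^n$ in place of $s$, and apply Theorem \ref{criterion} to $A^n$ and $B^n$. This gives sufficiency. For necessity, take a large $n$ for which distinct eigenvalues of $s$ on $(G_A\oplus G_B)\otimes\Q$ have distinct $n$th powers. Then $s$ is a rational polynomial in $s^n$ on this space. So a closed submodule and a surjection for $s^n$ are also such for $s$.

(2) Every factor map from an irreducible SFT onto $Y$ factors through the Fischer cover of $Y$ \cite{BKM}. So $Y$ is a factor of $\sigma_A$ if and only if its Fischer cover is. That cover is a computable irreducible SFT, and Theorem \ref{main} applies.
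\end{proof}

\begin{rem}
When the answer in Theorem \ref{main} is yes, a factor map can be found by enumerating block codes, since surjectivity of a given code is decidable. So the least range of a factor map, when there is one, is bounded by a computable function of $A$ and $B$. We make no claim about the efficiency of the algorithm.
\end{rem}

\begin{qu}
Is it decidable whether one reducible SFT is a factor of another?
\end{qu}

\end{document}
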